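\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Heavy-tailed polynomials with few real zeros]{Heavy-tailed random polynomials\\ with few or no real zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_n(x)=\xi_0+\xi_1x+\dots+\xi_nx^n$, where the coefficients are independent, identically distributed and belong to the strict domain of attraction of an $\alpha$-stable law, $0<\alpha<2$. We prove that for even $n$ the polynomial has no real zeros with probability $n^{-b+o(1)}$, where $b>0$ depends only on the stable law. This answers a question of Dembo, Poonen, Shao and Zeitouni. We express $b$ through a pair of stationary stable processes, show that it is continuous in the parameters, and compute its limits at both ends of the range of $\alpha$. For symmetric laws, $b$ tends to $3/4$ as $\alpha\to2$ and to $1$ as $\alpha\to0$.
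\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number $N_n$ of real zeros of the random polynomial
$$
f_n(x)=\sum_{k=0}^n\xi_kx^k,
$$
whose coefficients are independent identically distributed (i.i.d.) real random variables. Dembo, Poonen, Shao and Zeitouni~\cite{DPSZ} proved that $\P[N_n=0]=n^{-b+o(1)}$ along even $n$, with a universal constant $b$, if $\xi_0$ is centered, non-degenerate and has moments of all orders. The value $b=3/4$ was found by Poplavskyi and Schehr~\cite{PS}; a proof is given in~\cite{FTZ}. Ghosal and Mukherjee~\cite{GM} reduced the moment assumption to finite variance.

The authors of~\cite{DPSZ} raised the question whether a power law, perhaps with another exponent, still holds for coefficients attracted to a symmetric stable law. Their simulations for Cauchy coefficients pointed to an exponent near $0.86$. The asymptotics of $\E N_n$ for such coefficients are classical~\cite{LS,IM}, but to our knowledge the existence of the exponent was open for every non-Gaussian stable law. We prove the power law throughout every strict stable domain of attraction, symmetric or not (Theorem~\ref{theo:main}). We also prove that the exponent does vary with the index of stability (Theorem~\ref{theo:limits}).

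Our starting point is the method by which Iksanov, Kabluchko and Marynych~\cite{IKM} obtained local universality for random trigonometric polynomials. One writes the rescaled polynomial as a continuous image of a random walk, deduces a limit theorem in a space of analytic functions, and uses the stability of real zeros under perturbation. No rate of convergence is available, so the method does not by itself see events of polynomially small probability. We therefore apply it to blocks of coefficients with indices in $(e^i,e^{i+T}]$, where $T$ is fixed. To a block we attach two auxiliary terms, one at each end. If the second term is negative, absence of zeros is an open condition, and the auxiliary terms cancel when consecutive blocks are added. This gives the lower bound. If both terms are positive, non-negativity is a closed condition, and it gives the upper bound. In the limit the two conditions have the same exponential cost.

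Heavy tails create one further difficulty. A single large coefficient can control the polynomial over $w$ logarithmic scales, and this has probability about $e^{-w}$, which is not negligible here. For this reason the blocks in the upper bound have random endpoints, placed where no large coefficient is felt.

Splitting the real line into logarithmic scales near $\pm1$ is common to~\cite{DPSZ,DM,GM}. Our computation for $\alpha\to0$ uses the concave majorant of a Poisson process. Such majorants were linked to zeros of random polynomials by Kabluchko and Zaporozhets~\cite{KZ}, and the Markovian description of the vertices of a Poisson hull goes back to Groeneboom~\cite{Gr}.

Section~\ref{sec:results} contains the statements. Single blocks are studied in Section~\ref{sec:blocks} and decoupled in Section~\ref{sec:decoupling}. The theorems are proved in Section~\ref{sec:proofs}, with two elementary lemmas deferred to the Appendix. Zeros may be counted with or without multiplicities, and $N_n=\infty$ if $f_n\equiv0$. A function of $T$ is called \emph{negligible} if it is $o(e^{-AT})$ for every $A$.

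\section{Main results}\label{sec:results}

\subsection{The power law}
Up to a positive factor, a non-degenerate strictly stable L\'evy process $L$ is determined by its index $\alpha$ and by $\rho=\P[L(1)>0]$, through
\begin{equation}\label{eq:cf}
\E e^{\mathrm i\lambda L(1)}=\exp\big(-\lambda^\alpha e^{\mathrm i\pi\alpha(1/2-\rho)}\big),\qquad\lambda>0.
\end{equation}
The set $\mathcal A$ of admissible pairs $(\alpha,\rho)$ is given by $\rho\in[0,1]$ for $0<\alpha<1$, by $\rho\in(0,1)$ for $\alpha=1$, and by $\rho\in[1-1/\alpha,1/\alpha]$ for $1<\alpha\le2$. The L\'evy measure has density $c_\pm|x|^{-1-\alpha}$ on $\{\pm x>0\}$, where
\begin{equation}\label{eq:levy}
c_+=\pi^{-1}\Gamma(1+\alpha)\sin(\pi\alpha\rho),\qquad
c_-=\pi^{-1}\Gamma(1+\alpha)\sin(\pi\alpha(1-\rho));
\end{equation}
see~\cite{KP}. Take independent copies $L_0,L_1$ of $L$ and put
$$
Y_\nu(u)=e^{-u/\alpha}\int_0^\infty\exp(-te^{-u})\,\dd L_\nu(t),\qquad u\in\R,\quad\nu=0,1.
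$$
All such integrals are defined by integration by parts. By self-similarity, $Y_0$ and $Y_1$ are stationary.

\begin{theorem}\label{theo:exponent}
For every $(\alpha,\rho)\in\mathcal A$ the limit
$$
b(\alpha,\rho):=-2\lim_{u\to\infty}\frac1u\log\P\big[|Y_0(v)|>|Y_1(v)|\text{ for all }v\in[0,u]\big]
$$
exists and belongs to $(0,2]$.
\end{theorem}

We assume that for some $(\alpha,\rho)\in\mathcal A$ with $\alpha<2$ and some $a_n>0$,
\begin{equation}\label{eq:doa}
\frac{\xi_1+\dots+\xi_n}{a_n}\overset{d}{\longrightarrow}L(1).
\end{equation}
This covers all symmetric laws in a stable domain of attraction with $\alpha<2$. It also covers the whole domain when $\alpha<1$, and all its centered members when $\alpha>1$.

\begin{theorem}\label{theo:main}
Assume~\eqref{eq:doa} and let $b=b(\alpha,\rho)$.
\begin{itemize}
\item[(i)] As $n\to\infty$ through even integers,
$$
\P[N_n=0]=n^{-b+o(1)}.
$$
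The same holds for $\P[N_n\le k_n]$ whenever $0\le k_n=o(\log n)$.
\item[(ii)] If $\xi_0$ is unbounded both above and below, then for every fixed $k$ we have $\P[N_n=k]=n^{-b+o(1)}$ as $n\to\infty$ with $n-k$ even.
\end{itemize}
\end{theorem}

\begin{remark}
The processes $Y_0+Y_1$ and $Y_0-Y_1$ describe $f_n$ near $1$ and near $-1$. For $\alpha=2$ they are independent, which is why the exponent in~\cite{DPSZ} is four times the persistence exponent of one process. For $\alpha<2$ they are driven by the same jumps and must be treated together.
\end{remark}

\subsection{Dependence on the stable law}

\begin{theorem}\label{theo:limits}
The function $b$ is continuous on $\mathcal A$, and $b(2,1/2)=3/4$. For every $\rho\in[0,1]$,
$$
\lim_{\alpha\to0}b(\alpha,\rho)=2-\sqrt{2\max(\rho,1-\rho)}.
$$
\end{theorem}

\begin{remark}
Consequently every number in $(3/4,1)$ is the exponent of some symmetric coefficient law, and every number in $(2-\sqrt2,1)$ is the exponent of some law. We do not have a closed formula for $b$ when $0<\alpha<2$.
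\end{remark}

\section{Convergence of blocks as random analytic functions}\label{sec:blocks}

\subsection{The discrete and the stable model}
We treat two models in parallel. Each consists of independent processes $S_0,S_1$ with independent increments, and of positive numbers $\beta_0,\beta_1,\ldots$. In the \emph{stable model}, $S_\nu=L_\nu$ and $\beta_j=e^j$. In the \emph{discrete model},
$$
S_\nu(t)=\sum_{0\le k\le t,\ k\equiv\nu\ (\mathrm{mod}\ 2)}\xi_k,\qquad\beta_j=B(e^j)^\alpha.
$$
Here $B$ is positive, non-decreasing and regularly varying of index $1/\alpha$, with $B(2n)\sim a_n$. For integers $0\le i<j$ let
$$
F^\pm_{i,j}(s)=\int_{(e^i,e^j]}e^{-st}\,\dd(S_0\pm S_1)(t).
$$
We allow $i=-\infty$, meaning integration over $[0,e^j]$ with $S_\nu(0-)=0$. In the stable model we also allow $j=\infty$. In the discrete model, $F^\pm_{i,j}(s)$ is the sum of $\xi_kx^k$ over $e^i<k\le e^j$, evaluated at $x=\pm e^{-s}$.

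For a c\`adl\`ag function $x$ with $x(a)=0$,
\begin{equation}\label{eq:parts}
\int_{(a,a']}e^{-st}\dd x(t)=x(a')e^{-sa'}+s\int_a^{a'}x(t)e^{-st}\dd t.
\end{equation}
For $s\ge0$ this gives
\begin{equation}\label{eq:abel}
\Big|\int_{(a,a']}e^{-st}\dd x\Big|\le e^{-sa}\sup|x|,\qquad
\int_{(a,a']}e^{-st}\dd x\ge x(a')e^{-sa'}+e^{-sa}\inf x.
\end{equation}

Call $[0,1]$ cell $0$, and $(e^{j-1},e^j]$ cell $j$ for $j\ge1$. Let $M_j$ be the sum over $\nu=0,1$ of the largest absolute displacement of $S_\nu$ in cell $j$, measured from the start of the cell. The variables $Z_j=M_j^\alpha/\beta_j$ are independent. For every $\eps\in(0,1/10]$ there is $K\geq1$ such that for $t\ge1$ and $0\le i\le j$,
\begin{equation}\label{eq:A}
\P[Z_j>t]\le Kt^{-(1-\eps)},\qquad K^{-1}e^{(1-\eps)(j-i)}\le\beta_j/\beta_i\le Ke^{2(j-i)}.
\end{equation}
In the discrete model, the second part is Potter's bound~\cite[Theorem~1.5.6]{BGT}. The first follows from Etemadi's maximal inequality, because the absolute moments of any order $r<\alpha$ of the left side of~\eqref{eq:doa} are bounded in $n$~\cite[Lemma~5.2.2]{IL}. In the stable model, \eqref{eq:cf} gives $|1-\E e^{\mathrm i\lambda L(t)}|\le t|\lambda|^\alpha$, whence $\P[|L(t)|>x]\le8tx^{-\alpha}$. Etemadi's inequality then yields $\P[Z_j>t]\le K/t$ with an \emph{absolute} constant $K$.

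\subsection{Two events and a functional limit theorem}
Given $C>0$, the auxiliary terms are
$$
\psi_j(s)=(C\beta_j)^{1/\alpha}\exp(-se^j).
$$
In the following definitions the condition is imposed for both choices of $\pm$:
\begin{align*}
G_{i,j}(C)&=\Big\{\inf_{s\ge0}\ \big(\psi_i(s)+F^\pm_{i,j}(s)-\psi_j(s)\big)/\psi_i(s)>0\Big\},\\
H_{i,j}(C)&=\big\{\psi_i(s)+F^\pm_{i,j}(s)+\psi_j(s)\ge0\text{ for all }s\ge0\big\}.
\end{align*}
Let $H^*_{i,j}(C)$ be the event that the last condition holds with $\sigma_\pm F^\pm_{i,j}$ in place of $F^\pm_{i,j}$, for some $\sigma_+,\sigma_-\in\{-1,1\}$. All three events depend only on the cells $i+1,\dots,j$. Addition shows that
\begin{equation}\label{eq:telescope}
G_{i,j}(C)\cap G_{j,l}(C)\subset G_{i,l}(C).
\end{equation}
In the stable model the probabilities of the three events depend only on $T=j-i$. We denote them by $g_T(C)$, $h_T(C)$ and $h_T^*(C)$.

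\begin{lemma}\label{lem:fclt}
Fix $C>0$ and $T\in\N$. In the discrete model,
$$
\liminf_{i\to\infty}\P[G_{i,i+T}(C)]\ge g_T(C),\qquad
\limsup_{i\to\infty}\P[H^*_{i,i+T}(C)]\le h^*_T(C).
$$
As functions on $\mathcal A$, $g_T(C)$ is lower semicontinuous and $h_T^*(C)$ is upper semicontinuous.
\end{lemma}

\begin{proof}
We adapt the argument used in~\cite{IKM} for stable coefficients. Let $\mathcal H$ be the space of entire functions that are real on $\R$ and have a finite limit at $+\infty$. Convergence in $\mathcal H$ means uniform convergence on compact sets and on $[0,\infty)$. Define $\Phi$ on the Skorokhod space $D[1,e^T]$ by
$$
(\Phi x)(s)=\int_{(1,e^T]}e^{-s(t-1)}\dd x(t).
$$
We claim that $\Phi$ is a continuous map into $\mathcal H$. Let $x_m\to x$ in the $J_1$-topology; we may assume $x_m(1)=x(1)=0$. Then $x_m\to x$ in $L^1$ and at $e^T$, so $\Phi x_m\to\Phi x$ on compact sets by~\eqref{eq:parts}. For $s\geq0$ and small $\delta>0$ the same formula gives
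$$
|\Phi x_m(s)|\le\sup_{[1,1+\delta]}|x_m|+e^{-s\delta}\sup|x_m|,
$$
and likewise for $x$. The upper limit of the first term is at most $\sup_{[1,1+2\delta]}|x|$, which tends to $0$ with $\delta$. The claim follows.

By Skorokhod's invariance principle~\cite[Theorem~16.14]{Ka}, the independent processes $S_\nu(e^i\cdot)/B(e^i)$ converge weakly to $L_\nu$. Hence, jointly for both signs,
$$
\beta_i^{-1/\alpha}e^{s}F^\pm_{i,i+T}(se^{-i})\longrightarrow(\Phi L_0\pm\Phi L_1)(s)\quad\text{weakly on }\mathcal H.
$$
Also $\beta_{i+T}/\beta_i\to e^T$. The infimum over $[0,\infty)$ is continuous on $\mathcal H$. After division by $\psi_i$, the event $G$ is therefore an open condition and $H^*$ a closed one, and the portmanteau theorem applies. The last assertion follows in the same way, since by~\eqref{eq:cf} and~\cite[Theorem~15.17]{Ka} the law of the process $L$ is weakly continuous in $(\alpha,\rho)$.
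\end{proof}

\subsection{Comparison of the two events}
In the stable model define
$$
\theta(\alpha,\rho)=\inf_{C>0,\,T\in\N}\frac{-\log g_T(C)}T,\qquad
\theta^*=\min\{\theta(\alpha,\rho),\theta(\alpha,1-\rho)\}.
$$
It will turn out that $b=2\theta^*$.

For $\alpha<2$, the path of $L_0$ is a function of the Poisson process $\Pi$ of its jump times and sizes. Adding or deleting finitely many points adds or deletes exactly these jumps. Let $W$ be a set of intensity $\lambda<\infty$. Suppose that adding any point of $W$ to a configuration in an event $E$ produces one in $E'$. Then Mecke's formula~\cite[Theorem~4.1]{LP} gives
\begin{equation}\label{eq:mecke}
\lambda\,\P[E,\ \Pi(W)\le r]\le(r+1)\P[E'],\qquad r=0,1,\ldots.
\end{equation}

\begin{lemma}\label{lem:one}
If $\alpha<2$, then $\theta^*\le1$.
\end{lemma}

\begin{proof}
Replacing $L$ by $-L$ if necessary, assume $c_+>0$. Let $x^\pm$ be the displacement of $L_0\pm L_1$ from time $1$. Let $E$ be the event that $|x^\pm|\le D$ on $[1,2]$ and $|x^\pm|\le De^{T/\alpha}$ on $[1,e^T]$. Choose $D$ so that $\P[E]\ge1/2$ for all $T$. The set $W=(1,2]\times(3De^{T/\alpha},\infty)$ has intensity $\lambda=ce^{-T}$. After a point of $W$ is added to a configuration in $E$, we have $x^\pm\ge-D$ and $x^\pm(e^T)\ge2De^{T/\alpha}$. With $C=(2D)^\alpha$, \eqref{eq:abel} gives $F^\pm_{0,T}\ge\psi_T-\psi_0/2$. Thus $g_T(C)\ge\lambda(1/2-\lambda)$ by~\eqref{eq:mecke}, and we let $T\to\infty$.
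\end{proof}

\begin{lemma}\label{lem:shift}
For every $(\alpha,\rho)\in\mathcal A$ and $C>0$,
$$
\limsup_{T\to\infty}\frac1T\log h^*_T(C)\le-\theta^*.
$$
\end{lemma}

\begin{proof}
The four choices of $(\sigma_+,\sigma_-)$ arise from $(1,1)$ by exchanging $L_0$ with $L_1$ and by negating both processes. It therefore suffices to prove the bound for $h_T(C)$, with $\theta=\theta(\alpha,\rho)$ in place of $\theta^*$.

Put $I=(e^{T-1},e^T]$ and $y=2(2Ce^T)^{1/\alpha}$. Add to $L_0$ a non-decreasing function that grows by at least $y$ on $I$. This increases $F^\pm_{0,T}(s)$ by at least $y\exp(-se^T)$, and so maps $H_{0,T}(C)$ into $G_{0,T}(2C)$. Since $g_T(2C)\le e^{-\theta T}$, it remains to bound the cost of such a modification.

\smallskip\noindent{\sc Case $c_+>0$.} The intensity $\lambda>0$ of $W=I\times(y,\infty)$ does not depend on $T$. By~\eqref{eq:mecke},
$$
h_T(C)\le\P[\Pi(W)>T]+\lambda^{-1}(T+1)g_T(2C),
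$$
and the first term is negligible.

\smallskip\noindent{\sc Case $c_+=0$ and $1<\alpha<2$.} Fix $a\in(1/\alpha,1)$ and let $m=\lceil T^a\rceil$. The set $W=I\times(-\infty,-y/m]$ has intensity $\lambda=cm^\alpha$, so $\P[\Pi(W)<\lambda/2]$ is negligible, and $m\le\lambda/4$ for large $T$. On $\{\Pi(W)\ge\lambda/2\}$ delete $m$ uniformly chosen points of $W$. With respect to the law of $\Pi$, the image measure has density
$$
\frac{\lambda^m\,\Pi(W)!}{(\Pi(W)+m)!}\,\mathbf 1_{\{\Pi(W)+m\ge\lambda/2\}}\le4^m=e^{o(T)}.
$$
Hence $h_T(C)\le4^mg_T(2C)$ up to a negligible term.

\smallskip\noindent{\sc Case $\alpha=2$.} Add the function that grows linearly by $y$ on $I$ and is constant elsewhere. Its Cameron--Martin norm does not depend on $T$. By H\"older's inequality, $h_T(C)=O(g_T(2C)^r)$ for each $r\in(0,1)$.

\smallskip\noindent{\sc Case $c_+=0$ and $\alpha<1$.} Here $L_0$ and $L_1$ are decreasing, and no modification is needed. At $s=Te^{-T}/\alpha$ we have $\psi_0+\psi_T\le2C^{1/\alpha}$. So on $H_{0,T}(C)$ the process $L_0$ has no jump below $-2eC^{1/\alpha}$ during $(1,1/s]$. This has negligible probability.
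\end{proof}

\section{Decoupling of scales}\label{sec:decoupling}

Consider either model, restricted to the cells $0,\dots,J$, and let $\eps$ and $K$ be as in~\eqref{eq:A}. Fix a threshold $Q\ge1$. If $Z_j>Q$, the \emph{shadow} of cell $j$ is the interval
$$
[\,j-1-\eps R_j,\ j+R_j\,],\qquad R_j=\frac{\log Z_j}{1-2\eps}.
$$
Otherwise the shadow is empty. Let $U_j$ be the number of integers in the shadow. On $\{Z_j>Q\}$ we have $U_j\le2+(1+\eps)R_j$. Since $(1-5\eps)(1+\eps)\le(1-2\eps)^2$, \eqref{eq:A} implies
\begin{equation}\label{eq:shadow}
\E e^{(1-5\eps)U_j}\le1+e^2\,\E[Z_j^{1-2\eps};Z_j>Q]\le1+e^2K(1+1/\eps)Q^{-\eps}.
\end{equation}

Call an integer $i\in[0,J]$ \emph{free} if it lies in no shadow. If $i$ is free, then $Z_j\le Qe^{(1-2\eps)(i-j)}$ for $j\le i$, and $Z_j\le Qe^{(j-i)/\eps}$ for $j>i$. Put $s_i=e^{-i}/\alpha$. By~\eqref{eq:A}, for free $i$ and $s\ge s_i$,
\begin{equation}\label{eq:free}
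\begin{aligned}
M_{i-d}^\alpha&\le KQ\beta_i\,e^{-\eps d},&&d\ge0,\\
\big(M_{i+d}\,e^{-s(e^{i+d-1}-e^i)}\big)^\alpha&\le KQ\beta_i\exp\big((2+1/\eps)d+1-e^{d-1}\big),&&d\ge1.
\end{aligned}
\end{equation}
We sum these bounds using $\sum x_d^{1/\alpha}\le(\sum x_d^{1/2})^{2/\alpha}$. Note also that $\beta_0\le K\beta_i$, and that $\exp(-se^i)\ge e^{-1/\alpha}$ for $s\le s_i$. It follows that for some $C$ depending only on $\eps,K,Q$, and not on $\alpha$, every free $i$ satisfies
\begin{align}
\beta_0^{1/\alpha}+\sum_{j\le i}M_j&\le\psi_i(s)&&\text{for }0\le s\le s_i,\label{eq:past}\\
\sum_{i<j\le J}M_j\exp(-se^{j-1})&\le\psi_i(s)&&\text{for }s\ge s_i.\label{eq:future}
\end{align}

Now let $J=mT$. For $0\le l<m$, say that block $l$ is \emph{quiet} if there are signs $\sigma_+,\sigma_-$ such that
$$
\sigma_\pm F^\pm_{-\infty,J}(s)\ge-\beta_0^{1/\alpha}\qquad\text{for all }s\in[s_{(l+1)T},s_{lT}].
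$$

\begin{lemma}\label{lem:decoupling}
There is $C=C(\eps,K)$ with the following property. Let $0\le\gamma\le1-5\eps$, $D\ge1$ and $T\in\N$ satisfy $2eD(T+1)^2\le e^{\eps T}$. Suppose that for some integer $i_0\ge0$,
\begin{equation}\label{eq:hyp}
\P[H^*_{i,j}(C)]\le De^{-\gamma(j-i)}\qquad\text{whenever }i_0\le i<j\le i+T.
\end{equation}
Then for all $m$ and $k$,
$$
\P[\text{all but at most $k$ blocks are quiet}]\le\exp\big(-(\gamma-2\eps)J+T(k+i_0)+1\big).
$$
\end{lemma}

\begin{proof}
Choose $Q$ so that the right side of~\eqref{eq:shadow} is at most $e^\eps$, and take the corresponding $C$.

If $i<j$ are free integers in $[lT,(l+1)T]$ and block $l$ is quiet, then $H^*_{i,j}(C)$ occurs. Indeed, for $s_j\le s\le s_i$ write
$$
F^\pm_{i,j}=F^\pm_{-\infty,J}-F^\pm_{-\infty,i}-F^\pm_{j,J}.
$$
By~\eqref{eq:abel}, by~\eqref{eq:past} at $i$ and by~\eqref{eq:future} at $j$, we get $\sigma_\pm F^\pm_{i,j}\ge-\psi_i-\psi_j$. For $s\le s_j$, \eqref{eq:past} at $j$ gives $|F^\pm_{i,j}|\le\psi_j$. For $s\ge s_i$, \eqref{eq:future} at $i$ gives $|F^\pm_{i,j}|\le\psi_i$.

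Fix a set $\mathcal L$ of blocks with $lT\ge i_0$, and suppose that they are all quiet. For $l\in\mathcal L$ let $i_l$ and $j_l$ be the first and last free integers in $[lT,(l+1)T]$. If there are fewer than two, put $i_l=j_l=lT$ and let $H^*_{i_l,j_l}$ be the sure event. Call the cells $i_l+1,\dots,j_l$, $l\in\mathcal L$, \emph{inner}, and all other cells \emph{outer}.

The shadow of an inner cell is an interval that avoids the corresponding $i_l$ and $j_l$, so it lies in $(i_l,j_l)$. On the other hand, $[lT,(l+1)T)\setminus(i_l,j_l)$ contains at least $T-1-(j_l-i_l)$ integers that are not free. These must lie in shadows of outer cells. Hence
\begin{equation}\label{eq:cover}
\sum_{j\text{ outer}}U_j\ge\sum_{l\in\mathcal L}\big(T-1-(j_l-i_l)\big).
\end{equation}

We take a union bound over the at most $(T+1)^{2m}$ possible values of $(i_l,j_l)_{l\in\mathcal L}$. For deterministic values, the event~\eqref{eq:cover} and the events $H^*_{i_l,j_l}(C)$ depend on disjoint sets of cells, so they are independent. Bound the first by the exponential Markov inequality and~\eqref{eq:shadow}, and the others by~\eqref{eq:hyp}. The lengths $j_l-i_l$ cancel, leaving
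$$
\P[\text{all blocks in $\mathcal L$ are quiet}]\le e^{\eps(J+1)}\big(eD(T+1)^2\big)^me^{-\gamma T|\mathcal L|}.
$$
Finally, sum over the at most $2^m$ sets $\mathcal L$ with $|\mathcal L|\ge m-k-i_0$.
\end{proof}

\begin{lemma}\label{lem:positive}
For every $(\alpha,\rho)\in\mathcal A$ we have $\theta(\alpha,\rho)>0$.
\end{lemma}

\begin{proof}
Take $\eps=1/10$ in the stable model. For $j\ge r$ let
$$
E_j=\Big\{\min_\pm F^\pm_{j-r,j+r}(s_j)<-2e^{j/\alpha}\Big\}.
$$
By scaling, $\P[E_j]=\P[\kappa_r(L_0(1)-|L_1(1)|)<-2]$, where $\kappa_r>0$ increases with $r$. Thus $\P[E_j]\ge3c$ for some $c>0$ and all $r\geq1$. Choose $Q$ so that $\E e^{U_j/2}\le e^{c/4}$. By~\eqref{eq:free} we can then fix $r$ so that
$$
|F^\pm_{0,J}(s_j)-F^\pm_{j-r,j+r}(s_j)|\le e^{j/\alpha}\qquad\text{for every free }j\in[r,J-r].
$$
On $G_{0,J}(C)$ we have $F^\pm_{0,J}\ge-C^{1/\alpha}$. So on this event, if $\max(r,\log C)\le j\le J-r$ and $E_j$ occurs, then $j$ is not free.

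The probability that at least $cJ$ integers are not free is $O(e^{-cJ/4})$. The events $E_j$ are independent along each residue class modulo $2r$. By Hoeffding's inequality, the probability that fewer than $cJ$ of them occur in the above range is $O(e^{-c'J})$, where $c'>0$ does not depend on $C$. Since $g_T(C)^m\le g_{mT}(C)$ by~\eqref{eq:telescope}, we obtain $\theta\ge\min(c/4,c')$.
\end{proof}

\section{Probabilities of few real zeros}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{theo:exponent}}\label{subsec:stationary}
Denote the probability in the theorem by $p(u)$. By stationarity, $p(u)$ is the probability that $F^+_{-\infty,\infty}F^-_{-\infty,\infty}>0$ on $[ae^{-u},a]$, for any $a>0$.

\smallskip\noindent\emph{Lower bound.} We may assume $\theta^*=\theta(\alpha,\rho)<\infty$. Then $\rho>0$, because for decreasing $L$ the condition defining $G$ fails at $s=0$. Fix $C,T$ and let $J=mT$. By Lemma~\ref{lem:support} and~\eqref{eq:abel}, with positive probability $F^\pm_{-\infty,0}\ge\psi_0$ on $[0,1]$. The paths of $L$ are right-continuous and grow polynomially, so $e^sF^\pm_{0,\infty}(s)\to0$ a.s.\ as $s\to\infty$. By scaling there is $R$, independent of $J$, such that $F^\pm_{J,\infty}>-\psi_J$ on $[Re^{-J},\infty)$ with probability at least $1/2$. These two events and $G_{0,J}(C)$ are independent. Together they imply $F^\pm_{-\infty,\infty}>0$ on $[Re^{-J},1]$. Hence $p(J-\log R)\ge c\,g_T(C)^m$. As $p$ is monotone and $C,T$ are arbitrary,
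\begin{equation}\label{eq:plower}
\liminf_{u\to\infty}u^{-1}\log p(u)\ge-\theta^*.
\end{equation}

\noindent\emph{Upper bound.} Outside an event of probability $O(e^{-2J})$ we have $Z_j\le e^{2j}$ for all $j>J$. Then, for large $J$ and $s\ge J^2e^{-J}$,
$$
|F^\pm_{J,\infty}(s)|\le\sum_{j>J}e^{3j/\alpha}\exp(-se^{j-1})\le1.
$$
If in addition $F^\pm_{-\infty,\infty}$ have no zeros in $[s_J,s_0]$, all but $O(\log J)$ blocks are quiet. So whenever the hypotheses of Lemma~\ref{lem:decoupling} hold,
\begin{equation}\label{eq:pupper}
\limsup_{u\to\infty}u^{-1}\log p(u)\le-(\gamma-2\eps).
\end{equation}
Take $\gamma=(1-5\eps)\min(\theta^*,1)$. Lemma~\ref{lem:shift} provides $D$ such that~\eqref{eq:hyp} holds for all $0\leq i<j$, and we then choose $T$ large. Letting $\eps\to0$ bounds the upper limit by $-\min(\theta^*,1)$. For $\alpha<2$, Lemmas~\ref{lem:one} and~\ref{lem:positive} now give $b=2\theta^*\in(0,2]$.

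For $\alpha=2$, the processes $Y_0\pm Y_1$ are independent, centered and Gaussian, with correlation function $1/\cosh(u/2)$. Such a process stays positive on $[0,u]$ with probability $e^{-3u/16+o(u)}$; see~\cite{PS,FTZ}. Hence $b=3/4$. Our two bounds read $\min(\theta^*,1)\le3/8\le\theta^*$, so $b=2\theta^*$ in this case too.\qed

\subsection{Proof of Theorem~\ref{theo:main}}
\emph{Upper bound.} Fix $\eps$, and let $\gamma=(1-5\eps)\theta^*$ and $C=C(\eps,K)$. By Lemma~\ref{lem:shift} there is $D\ge1$ with $h_d^*(C)\le\frac12De^{-\gamma d}$ for all $d$. Choose $T$ as in Lemma~\ref{lem:decoupling}. By Lemma~\ref{lem:fclt}, the discrete model satisfies~\eqref{eq:hyp} for some $i_0$.

Let $J$ be the largest multiple of $T$ with $e^J\le n/3$. For a suitable $A$, we have $\max_{k\le n}|\xi_k|\le n^A$ outside an event of probability $O(n^{-3})$. Then, for large $n$ and $s\ge J^2e^{-J}$,
$$
|f_n(\pm e^{-s})-F^\pm_{-\infty,J}(s)|\le n^{A+1}e^{-J^2}\le\beta_0^{1/\alpha}.
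$$
If also $N_n\le k_n$, then all but $2k_n+O(\log J)=o(J)$ blocks are quiet. The same applies to the reversed polynomial $x^nf_n(1/x)$. The two conclusions concern disjoint sets of coefficients, so Lemma~\ref{lem:decoupling} gives
$$
\P[N_n\le k_n]\le n^{-2(\gamma-2\eps)+o(1)}+O(n^{-3}).
$$
Letting $\eps\to0$ proves the upper bounds in (i) and (ii).

\smallskip\noindent\emph{Lower bound in} (i). Changing the sign of the coefficients if necessary, assume $\theta^*=\theta(\alpha,\rho)$. As before, $\rho>0$. Choose $C,T$ with $g_T(C)>e^{-(\theta^*+\eps)T}$. By Lemma~\ref{lem:fclt} and~\eqref{eq:A}, there are $A$ and $i_0$ such that for $i\ge i_0$ the event
$$
G'_i=G_{i,i+T}(C)\cap\{M_{i+1}+\dots+M_{i+T}\le AB(e^i)\}
$$
has probability at least $e^{-(\theta^*+\eps)T}$. Enlarge $i_0$ so that Lemma~\ref{lem:start} applies to it. Let $J$ be the largest number of the form $i_0+mT$ with $e^J\le n/4$.

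Let $E$ be the event that the coefficients with $k\le e^{i_0}$ lie in the bounded set from Lemma~\ref{lem:start}, and that $G'_{i_0},G'_{i_0+T},\dots,G'_{J-T}$ occur. By independence, $\P[E]\ge cn^{-\theta^*-\eps}$. By~\eqref{eq:telescope} and~\eqref{eq:A}, there are $\eta,A_1>0$, independent of $n$, such that on $E$
\begin{equation}\label{eq:half}
\sum_{k\le e^J}\xi_kx^k>2\eta B(n)|x|^{e^J}\quad(-1\le x\le1),\qquad\sum_{j\le J}M_j\le A_1B(n).
\end{equation}
Let $\tilde E$ be the same event for the reversed coefficients.

Let $k_1,\dots,k_2$ be the indices strictly between $e^J$ and $n-e^J$. Let $E'$ be the event that these middle coefficients satisfy three conditions:
\begin{itemize}
\item over every subinterval, the even-indexed ones sum to more than $-\eta B(n)$, and the odd-indexed ones sum to less than $\eta B(n)$ in modulus;
\item the sum of all even-indexed ones exceeds $(2A_1+\eta)B(n)$;
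\item each has modulus at most $n^{2/\alpha}$.
\end{itemize}
The last condition has probability tending to $1$. By Lemma~\ref{lem:support} and the invariance principle, $\liminf\P[E']>0$.

On $E\cap\tilde E\cap E'$, for $-1\le x\le1$, summation by parts as in~\eqref{eq:abel} gives
$$
\sum_{k=k_1}^{k_2}\xi_kx^k\ge2A_1B(n)|x|^{k_2}-2\eta B(n)|x|^{k_1},\qquad
\Big|\sum_{k>k_2}\xi_kx^k\Big|\le2A_1B(n)|x|^{k_2}.
$$
Together with~\eqref{eq:half}, this shows that $f_n>0$ on $[-1,1]$. Since $n$ is even, $E'$ is invariant under reversal, so the reversed polynomial is also positive on $[-1,1]$. Thus $f_n>0$ on $\R$. The three events are independent, and so $\P[N_n=0]\ge cn^{-2\theta^*-2\eps}$. We note that on their intersection $|\xi_j|\le A_2(1+j)^{2/\alpha}$ for all $j\le n$, with $A_2$ independent of $n$.

\smallskip\noindent\emph{Lower bound in} (ii). Write $f_n(x)=\sum_{j<k}\xi_jx^j+x^kq(x)$ and apply the preceding construction to $q$. Use the first case in the proof of Lemma~\ref{lem:start}, with both extreme coefficients of $q$ replaced by a large constant $R$. We obtain an event of probability at least $cn^{-2\theta^*-2\eps}$, determined by $\xi_{k+1},\dots,\xi_{n-1}$, on which the modified $q$ is positive on $\R$ and obeys the coefficient bound just noted. Require also that $\xi_k\ge R$ and $\xi_n\in[R,R']$, with $R'$ so large that this has positive probability. Then, for a constant $A_3$,
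\begin{equation}\label{eq:q}
q(x)\ge\xi_k-R\quad(x\in\R),\qquad|q(z)-\xi_k|\le A_3\quad(z\in\mathbb C,\ |z|\le1/2).
\end{equation}

Finally, put $t_j=t^{k^2+1-(k-j)^2}$ and require $|\xi_j|\in[t_j,2t_j]$ for $j<k$ and $\xi_k\in[t_k,2t_k]$. The tail of $|\xi_0|$ is regularly varying and $\xi_0$ is unbounded above, so this has positive probability for some arbitrarily large $t$. On the circle $|z|=\frac12t^{-2(k-j)}$, where $0\le j\le k$, we have $|\xi_iz^i|/|\xi_jz^j|=O(t^{-(i-j)^2})$ for $0\le i\le k$. Fix such a $t$, large enough. By~\eqref{eq:q} and Rouch\'e's theorem, $f_n$ has exactly $j$ zeros inside the $j$-th circle. Each of the $k$ annuli thus holds a single zero, which is real because non-real zeros come in conjugate pairs. For real $|x|\ge1/2$, \eqref{eq:q} shows that $|x^kq(x)|$ exceeds the modulus of the remaining terms. Hence $N_n=k$.\qed

\subsection{Proof of Theorem~\ref{theo:limits}}
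The value $b(2,1/2)$ was found in Section~\ref{subsec:stationary}. Consider a sequence of stable models satisfying~\eqref{eq:A} with a common $K$, and let $0<\tau\le1$. Suppose that for every $C$,
\begin{equation}\label{eq:criterion}
\limsup h_T^*(C)\le e^{-\tau T+o(T)}\qquad\text{as }T\to\infty,
\end{equation}
where the upper limit is taken along the sequence, for fixed $T$. Then $\liminf\theta^*\ge\tau$. To see this, take $\gamma=(1-5\eps)\tau$ and $C=C(\eps,K)$. Choose $D\ge1$ with $\limsup h^*_d(C)\le\frac12De^{-\gamma d}$ for all $d$, and then $T$ as in Lemma~\ref{lem:decoupling}. Condition~\eqref{eq:hyp} involves finitely many lengths, so all but finitely many of the models satisfy it. For these, \eqref{eq:plower} and~\eqref{eq:pupper} give $\theta^*\ge\gamma-2\eps$.

\smallskip\noindent\emph{Continuity.} By Lemma~\ref{lem:fclt}, $\theta^*$ is an infimum of upper semicontinuous functions, hence upper semicontinuous. Along a sequence converging in $\mathcal A$, Lemmas~\ref{lem:fclt} and~\ref{lem:shift} give~\eqref{eq:criterion}, with $\tau$ equal to the value of $\theta^*$ at the limit. This proves lower semicontinuity.

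\smallskip\noindent\emph{The Poisson picture for small $\alpha$.} Let $\alpha\to0$ with $\rho$ fixed. By~\eqref{eq:levy}, $\kappa:=2(c_++c_-)/\alpha\to2$. Multiply $L_0,L_1$ by $\kappa^{-1/\alpha}$. This changes neither $\theta^*$ nor $p(u)$, and~\eqref{eq:A} still holds with a common $K$.

Represent a jump of size $\Delta$ at time $t>1$, of either process, by the point $(t,y)=(t,\alpha\log|\Delta|)$. These points form a Poisson process $\Xi$ with intensity $e^{-y}\dd t\,\dd y$, which does not depend on $\alpha$. Call a point \emph{good} if it represents a positive jump of $L_0$. Given $\Xi$, the points are good independently, with a probability that tends to $z:=\rho/2$.

For $\alpha<1$ the processes are the sums of their jumps. A point with $t\le e^T$ contributes a term of modulus $e^{(y-vt)/\alpha}$ to $F^\pm_{0,T}(v/\alpha)$, and the term is positive in both functions exactly when the point is good. In the same way $\psi_0$ and $\psi_T$ correspond to the points
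$$
(t_0,y_0)=(1,\log C)\qquad\text{and}\qquad P_T=(e^T,y_0+T).
$$
The sum of $e^{2y}$ over the points with $t\le e^T$ is a.s.\ finite. This justifies dominated convergence as $\alpha\to0$ below.

Let $(t_l,y_l)$, $l\ge0$, be the successive vertices of the least concave majorant of $\Xi\cup\{(t_0,y_0)\}$. Let $w_l$ be the reciprocal slope of the edge ending at vertex $l$, and $w_0=0$. Use the coordinates $t=t_{l-1}+wr$, $y=y_{l-1}+r$ with $r>0$. Given the vertices up to $l-1$, the points with $w>w_{l-1}$ are still unexplored. They have intensity $e^{-y_{l-1}}\dd w\cdot re^{-r}\dd r$, and vertex $l$ is the one with the smallest $w$. Therefore the increments $y_l-y_{l-1}$ are i.i.d.\ with density $re^{-r}$, and
$$
w_l=w_{l-1}+e^{y_{l-1}}\mathcal E_l,
$$
where the $\mathcal E_l$ are i.i.d.\ standard exponential and independent of those increments.

We may thus regard $y_l-y_0$ as the $2l$-th arrival of a unit-rate Poisson process $\Lambda$. Put $x=T-\sqrt T$ and let $V=\lfloor\Lambda(x)/2\rfloor$ be the number of $l\geq1$ with $y_l-y_0\le x$. Summing the Poisson series gives
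\begin{equation}\label{eq:gf}
e^{-(1-\sqrt z)x}\le\E z^V\le(1+x)e^{-(1-\sqrt z)x}.
\end{equation}
The event $\Omega=\{\mathcal E_1+\dots+\mathcal E_{V+1}\le T^2\}$ fails with negligible probability. On $\Omega$,
\begin{equation}\label{eq:vertices}
w_l\le CT^2e^x,\qquad t_l\le1+CT^2e^x(y_l-y_0),\qquad l\le V+1.
\end{equation}

\noindent\emph{Lower bound for $\theta^*$.} Let $T$ be large, suppose that $\Omega$ occurs, and let $1\le l\le V$. For $1/w_{l+1}<v<1/w_l$, vertex $l$ is the unique maximizer of $y-vt$ on $\Xi\cup\{(t_0,y_0)\}$. By~\eqref{eq:vertices}, $t_l\le e^T/2$ and $v(e^T-t_l)>T$, so its value also exceeds that of $P_T$. For small $\alpha$, its term at $s=v/\alpha$ is then larger in modulus than all other terms together. So $H_{0,T}(C)$ forces the vertices $1,\dots,V$ to be good, and
$$
\limsup_{\alpha\to0}h_T(C)\le\E z^V+\P[\Omega^c].
$$
Apply this to $\rho$ and to $1-\rho$. By~\eqref{eq:gf}, condition~\eqref{eq:criterion} holds with
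$$
\tau=1-\sqrt{\max(\rho,1-\rho)/2}.
$$
Hence $\liminf_{\alpha\to0}\theta^*\ge\tau$.

\smallskip\noindent\emph{Upper bound for $\theta^*$.} Assume $\rho\ge1/2$ and take $C=1$, so that $y_0=0$. Let $\Omega'$ be the event that $\Lambda$ has no arrival in $(x,T]$ and at least two in $(T,T+1]$. It is independent of $V$ and has probability $ce^{-\sqrt T}$. On $\Omega\cap\Omega'$ we have $T<y_{V+1}\le T+1$ and, for large $T$, $t_{V+1}<e^T$. Given the vertices up to $V+1$, the set $(t_{V+1},e^T]\times[y_{V+1},\infty)$ then contains no point of $\Xi$ with probability at least $e^{-1}$.

Suppose that all this happens and that the vertices $1,\dots,V+1$ are good. Let $\varphi\ge0$ be the polygonal function through the vertices $0,\dots,V+1$, continued as a constant to the right. All other points with $t\le e^T$, including $P_T$, lie strictly below its graph. Put $\mu(v)=\max_{0\le l\le V+1}(y_l-vt_l)$. For every $v\ge0$, the moduli of the terms of these other points sum to at most
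$$
e^{\mu(v)/\alpha}\sum e^{-(\varphi(t)-y)/\alpha}.
$$
The last sum does not depend on $v$ and tends to $0$ with $\alpha$. So for small $\alpha$ we have $\psi_0+F^\pm_{0,T}-\psi_T\ge\psi_0/2$ on $[0,\infty)$, and $G_{0,T}(1)$ occurs. By Fatou's lemma and~\eqref{eq:gf},
$$
\liminf_{\alpha\to0}g_T(1)\ge e^{-1}\big(ce^{-\sqrt T}\,\E z^{V+1}-\P[\Omega^c]\big)=e^{-\tau T+o(T)}.
$$
The definition of $\theta$ now gives $\limsup_{\alpha\to0}\theta^*\le\tau$. Therefore $b=2\theta^*\to2\tau$, as claimed.\qed

\section{Appendix}

The first lemma is used to join the two halves of the polynomial.

\begin{lemma}\label{lem:support}
Let $(\alpha,\rho)\in\mathcal A$ with $\rho>0$, and let $\eta,A>0$. With positive probability,
$$
\inf_{0\le t'\le t\le1}(L_0(t)-L_0(t'))>-\eta,\qquad
\sup_{0\le t'\le t\le1}|L_1(t)-L_1(t')|<\eta,\qquad L_0(1)>A.
$$
\end{lemma}

\begin{proof}
Choose $R$ so that $\{\sup_{[0,1]}|L|<R,\ L(1)>1/R\}$ has positive probability. If $\rho<1$, require the same of $\{\sup_{[0,1]}|L|<R,\ L(1)<0\}$. Divide $[0,1]$ into $r$ equal intervals, and call the rescaled versions of these events an up-step and a down-step.

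If $\rho<1$, always stepping towards $0$ keeps $|L|\le2Rr^{-1/\alpha}$. If $\rho=1$, then $\alpha<1$, and $r$ up-steps keep $|L|\le Rr^{1-1/\alpha}$. Taking $r$ large, we see that $L$ has oscillation less than $\eta$ with positive probability. This deals with $L_1$.

If $c_+>0$, add a jump larger than $A+\eta$ to such a path and use~\eqref{eq:mecke} to deal with $L_0$. Otherwise $\alpha>1$. Then $r$ up-steps give $L(1)>r^{1-1/\alpha}/R$, with no decrease larger than $2Rr^{-1/\alpha}$, and we again take $r$ large.
\end{proof}

The second lemma supplies the first auxiliary term.

\begin{lemma}\label{lem:start}
Assume~\eqref{eq:doa} with $\rho>0$, and let $C>0$. For every large $i$ there is a bounded set, containing $(\xi_k)_{k\le e^i}$ with positive probability, on which
$$
\sum_{k\le e^i}\xi_kx^k>C^{1/\alpha}B(e^i)|x|^{e^i}\qquad\text{for all }x\in[-1,1].
$$
\end{lemma}

\begin{proof}
If $\xi_0$ is unbounded above, restrict the coefficients with $k\ge1$ to a bounded set of positive probability. Every sufficiently large value of $\xi_0$ then works.

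Otherwise $c_+=0$, so $\alpha>1$, $\E\xi_0=0$ and $B(t)=o(t)$. The support of $\xi_0$ contains points $a>0$ and $-a'<0$. Fix an even $r\ge2(a+a')/a$ and put $d=\lfloor e^i\rfloor$. The polynomial
$$
P(x)=a\sum_{k=0}^dx^k-(a+a')\sum_{1\le l\le d/r}x^{lr-1}
$$
has coefficients in $\{a,-a'\}$. For $0\le y\le1$, the power $y^{lr-1}$ is at most the mean of $y^{(l-1)r},\dots,y^{lr-1}$, and $lr-1$ is odd. Hence
$$
P(y)\ge\frac a2(1+dy^d),\qquad P(-y)\ge\frac a2(1-y)+(a+a')\lfloor d/r\rfloor y^d.
$$
Since $B(e^i)=o(d)$, the polynomial $P$ satisfies the required strict inequality for large $i$. By compactness of $[-1,1]$, so do all polynomials with nearby coefficients, and these have positive probability.
\end{proof}

\end{document}
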